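\documentclass[a4paper]{article}
\usepackage{a4,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Hs}{\mathcal{H}^s_\infty}

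\begin{document}

\title{Ahlfors regular $p$-admissible measures\\ are uniformly rectifiable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract}.
We prove that a closed Ahlfors regular set in $\R^n$ is uniformly
rectifiable as soon as it supports a $p$-Poincar\'e inequality for some
finite $p$. This was previously known, by a theorem of Azzam, when $p$ is
at most the dimension of the set. Our constants are independent of $n$,
and $\R^n$ can be replaced by any superreflexive Banach space.

More generally, a Lipschitz map from a complete Ahlfors regular metric
space with a Poincar\'e inequality into a superreflexive space splits, on
each ball, into a controlled number of bi-Lipschitz pieces and a piece
with small image. Both results come from a quantitative differentiation
theorem, with polynomial bounds, in which the measure only needs to be
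doubling and to support a Poincar\'e inequality.
}

\section{Introduction}

Poincar\'e inequalities have been a standard assumption in analysis on
metric spaces since Heinonen--Koskela~\cite{HeKo}. They hold on
many spaces which are far from Euclidean, such as the Heisenberg group
and the fractals of Bourdon--Pajot~\cite{BoPa} and Laakso~\cite{Laakso}.
Cheeger~\cite{Cheeger} discovered that subsets of $\R^n$ are much more
rigid. By his work and De~Philippis--Marchese--Rindler~\cite{DMR}, a
closed Ahlfors regular set in $\R^n$ with a Poincar\'e inequality is
rectifiable, see \cite[Theorem~1.1]{Azzam}. The hypotheses here are scale
invariant, so one would expect the following scale invariant conclusion.

\begin{deff}
A metric space $X$ with a Borel measure $\mu$ is \emph{Ahlfors
$s$-regular}, $s>0$, if $\mu(B(x,r))$ is comparable to $r^s$ for $x\in X$
and $0<r\le\diam X$. It is \emph{uniformly rectifiable} if moreover $s$
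is an integer and there is $M$ such that each of these balls contains a
set of measure at least $r^s/M$ which is $M$-bi-Lipschitz equivalent to a
subset of $\R^s$.
\end{deff}

For sets in $\R^n$ this is the notion studied in
David--Semmes~\cite{DS}. For metric spaces, see
Bate--Hyde--Schul~\cite{BHS}.

Azzam~\cite{Azzam} proved that a closed Ahlfors $s$-regular set in $\R^n$,
with integer $s\ge2$, is uniformly rectifiable if it supports an
$s$-Poincar\'e inequality. A converse has recently been given by
Hyde--Villa--Violo~\cite{HVV}. Azzam's proof uses the Loewner property,
which is equivalent to the $s$-Poincar\'e inequality, as well as
compactness arguments in $\R^n$. It leaves open the range $p>s$, in which
the $p$-Poincar\'e inequality is strictly weaker. For instance, the
bow-tie $\{x\in\R^2:x_1x_2\ge0\}$ supports it only for $p>2$. Our first
result removes the restrictions both on $p$ and on the ambient dimension.

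\begin{thm}\label{thm-UR}
Let $X$ be a closed subset of a superreflexive Banach space $Y$. If
$(X,\mu)$ is Ahlfors $s$-regular and supports a $p$-Poincar\'e inequality
for some $1\le p<\infty$, then $s$ is an integer and $X$ is uniformly
rectifiable. The constant $M$ depends only on $s$, $p$, $Y$ and the
regularity and Poincar\'e constants.
\end{thm}

Taking $Y=\ell^2$ gives dimension-free bounds for subsets of $\R^n$.
Some condition on $Y$ is needed, since Laakso's spaces of noninteger
dimension embed isometrically into $\ell^\infty$.
Theorem~\ref{thm-UR} is obtained by applying the following result to the
inclusion map. Here $\Hs$ is the $s$-dimensional Hausdorff content.

\begin{thm}\label{thm-pieces}
Let $X$ be a complete Ahlfors $s$-regular metric space supporting a
$p$-Poincar\'e inequality, $1\le p<\infty$, and let $Y$ be superreflexive.
For each $\theta>0$ there is $M$, depending only on $\theta$ and the
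parameters in Theorem~\ref{thm-UR}, with the following property. If
$f:X\to Y$ is $1$-Lipschitz and $B$ is a ball of radius $r\le\diam X$,
then there are Borel sets $E_1,\dots,E_M\subset B$ such that
\begin{enumerate}
\item[\textup{(a)}] $\Hs\bigl(f\bigl(B\setminus\bigcup_iE_i\bigr)\bigr)\le\theta r^s$\textup{;}
\item[\textup{(b)}] $f$ is $M$-bi-Lipschitz on each $E_i$\textup{;}
\item[\textup{(c)}] each $E_i$ is $M$-bi-Lipschitz equivalent to a subset
of\/ $\R^s$ if $s$ is an integer, and is empty otherwise.
\end{enumerate}
\end{thm}

Decompositions of this kind originate in G.~David~\cite{David88} and
Jones~\cite{Jones}. They were obtained for maps from Euclidean cubes into
metric spaces by Schul~\cite{Schul}, and for maps between certain metric
manifolds by G.~C.~David~\cite{David16}. For general Ahlfors regular
spaces with a Poincar\'e inequality, David--Kinneberg~\cite{DaKi} found
countably many bi-Lipschitz pieces for maps into $\R^s$, without control
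of the constants.

Behind both theorems lies Theorem~\ref{thm-corona}, which does not require
Ahlfors regularity. It says that, at all locations and scales outside a
Carleson family, $f$ is approximately a Lipschitz quotient map onto an
affine subspace, and that the direction of this subspace rarely needs to
be changed. For Euclidean targets, the corresponding infinitesimal
statement about blow-ups is known from G.~C.~David~\cite{David15} and
Cheeger--Kleiner--Schioppa~\cite{CKS}. Other forms of quantitative
differentiation appear in Cheeger~\cite{Cheeger12} and, for RCD spaces,
in Hyde~\cite{Hyde}. Further consequences, on affine approximation and on
compression of Lipschitz maps, are collected in Section~\ref{sect-cons}.

The first step of the proof resembles an argument in
Bj\"orn--Bj\"orn--Shanmugalingam~\cite[Theorem~4.6]{BBS}. For
$d\mu=w\,dx$ on $\R$, they test the Poincar\'e inequality with functions
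which are constant on two intervals flanking an interval $I$, and the
optimal choice gives the $A_p$ condition on $I$. This condition bounds
$1/w$ in $L^{p/(p-1)}(I,\mu)$, and $1/w$ is the vector field carrying a
unit flux from one flanking interval to the other. In a metric space we
use two balls instead, and obtain such a field by duality. (For related
dual forms of the Poincar\'e inequality, see
F\"assler--Orponen~\cite{FaOr}.) The derivative of $f$ along this field
can oscillate wildly, but its averages form a martingale and are thus
nearly constant at most scales. At such scales, the image of $f$ turns
out to be almost invariant under translations by the average. If the
image is not yet close to the span of the directions found so far, then
two new balls produce one more direction.

Finding transversal directions one at a time is also the strategy
in~\cite{Azzam}, where they come from curve families. Cubes are
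classified by their number of invariant directions in Merlo's
proof~\cite{Merlo} of the WALA conjecture, which derives uniform
rectifiability in $\R^n$ from affine approximation of Lipschitz functions.
We do not use the results of these two papers.

\section{Metric spaces and superreflexive spaces}

From now on, $(X,d)$ is a complete metric space with more than one point,
and $\mu$ is a Borel measure which is positive and finite on balls. Balls
are open, $tB(x,r)=B(x,tr)$, and $u_A$ is the $\mu$-average of $u$
over~$A$. We always assume that $\mu$ is \emph{$p$-admissible}, i.e.\
that it is doubling and that the \emph{$p$-Poincar\'e inequality}
\begin{equation}\label{eq-PI}
\frac1{\mu(B)}\int_B|u-u_B|\,d\mu
\le C_{\rm PI}\,r\biggl(\frac1{\mu(\la B)}\int_{\la B}g^p\,d\mu\biggr)^{1/p}
\end{equation}
holds, with fixed $C_{\rm PI}$ and $\la\ge1$, for all balls $B=B(x,r)$,
all locally integrable $u$ and all upper gradients $g$ of $u$,
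see~\cite{HeKo}. For Lipschitz $u$ one can take
\[
g(x)=\Lip u(x):=\limsup_{y\to x}\frac{|u(y)-u(x)|}{d(x,y)}.
\]
By H\"older's inequality we may assume that $p>1$, and we put
$p'=p/(p-1)$. The doubling property provides $\sigma>0$ such that
\begin{equation}\label{eq-sigma}
\mu(B(x,R))\le C(R/r)^\sigma\mu(B(y,r))
\quad\text{if }y\in B(x,R)\text{ and }0<r\le R.
\end{equation}
Hence an $r$-separated subset of $B(x,R)$ has at most $C(R/r)^\sigma$
points. In the Ahlfors $s$-regular case we take $\sigma=s$.

We let $Y$ be a real \emph{superreflexive} Banach space, i.e.\ one with an
equivalent uniformly convex norm. Two facts from Pisier~\cite{Pisier} are
needed. First, there are $q<\infty$ and $C$ such that
\begin{equation}\label{eq-cotype}
\sum_{i\ge1}\|M_i-M_{i-1}\|_{L^q}^q\le C\sup_i\|M_i\|_{L^q}^q
\end{equation}
for all $Y$-valued martingales. Second, $Y$ has an equivalent norm whose
modulus of smoothness is of power type. Such a norm has a H\"older
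continuous derivative on its unit sphere, see \cite[Chapter~IV]{DGZ}.
Composing it with a cutoff function gives $0<\alpha\le1$, $c>0$ and a
Fr\'echet differentiable $\psi:Y\to[0,1]$ such that $\psi(y)=1$ for
$\|y\|\le c$, $\psi(y)=0$ for $\|y\|\ge1$, and
\begin{equation}\label{eq-psi}
\|\psi'(y)\|\le C,\qquad\|\psi'(y)-\psi'(z)\|\le C\|y-z\|^\alpha
\quad\text{for }y,z\in Y.
\end{equation}

By the \emph{data} we mean $p$, $Y$, the constants in \eqref{eq-PI}
and~\eqref{eq-sigma} including $\sigma$, and the Ahlfors regularity
constant when there is one. Positive constants denoted by $C$ and $c$
depend only on the data and can change at each occurrence. All the
parameters $\eps$, $\de$ and $\tau$ below belong to $(0,\frac12]$, so that
constant factors can be absorbed into expressions such as $\eps^{-C}$.

We shall use the following differentiation theorem, due to
Cheeger~\cite{Cheeger} for real-valued functions and to
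Cheeger--Kleiner~\cite{ChKl} for targets with the Radon--Nikod\'ym
property, which include $Y$.

\begin{thm}\label{thm-CK}
There are countably many disjoint Borel sets $U_i$, covering almost all
of $X$, and Lipschitz maps $\varphi_i:X\to\R^{n_i}$ such that
$|\zeta|_x:=\Lip(\zeta\circ\varphi_i)(x)$ is a norm on $(\R^{n_i})^*$ for
a.e.\ $x\in U_i$, and the following holds. If $f$ is a Lipschitz map from
$X$ to $Y$ or to $\R$, then for a.e.\ $x\in U_i$ there is a unique linear
map $df(x)$, depending measurably on $x$, such that
\[
f(y)-f(x)=df(x)(\varphi_i(y)-\varphi_i(x))+o(d(x,y))\quad\text{as }y\to x.
\]
\end{thm}

In particular, $|du(x)|_x=\Lip u(x)$ a.e.\ for real-valued Lipschitz $u$.
A \emph{vector field} $W$ is a measurable choice of $W(x)\in\R^{n_i}$ for
$x\in U_i$. We write $|W|(x)$ for the norm of $W(x)$ dual to
$|\cdot|_x$, and $D_Wf=df(W)$. It is immediate from Theorem~\ref{thm-CK}
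that $D_W$ is linear, that it obeys the product rule and the chain rule
for compositions with Fr\'echet differentiable Lipschitz functions, and
that $\|D_Wf\|\le|W|$ a.e.\ when $f$ is $1$-Lipschitz. As the fibres are
finite-dimensional, the dual of the space of $L^p$ covector fields is the
space of $L^{p'}$ vector fields.

\section{Cubes and trees}

By Christ~\cite[Theorem~11]{Christ}, there are constants
$0<a\le\frac12$ and $\ell_0,\beta>0$, depending only on the data, and
families $\cD_j$, $j\in\Z$, of disjoint open sets, called \emph{cubes},
with the following properties. Here $\ell(Q)=\ell_j:=\ell_0a^j$ is the
\emph{size} of $Q\in\cD_j$.
\begin{enumerate}
\item[(a)] Each generation $\cD_j$ covers almost all of $X$.
\item[(b)] Each cube in $\cD_{j+1}$ is contained in a cube in $\cD_j$, its
\emph{parent}.
\item[(c)] $\diam Q<\ell(Q)$, and $Q$ contains a ball $B(x_Q,c\ell(Q))$.
\item[(d)] For $0<t\le1$, the set of points within distance $t\ell(Q)$ of
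both $Q$ and $X\setminus Q$ has measure at most $Ct^\beta\mu(Q)$.
\end{enumerate}
In \cite{Christ}, (d) is stated for the points inside $Q$. Applying it
also to the boundedly many neighbours of $Q$ gives the form above.

Cubes from different generations are regarded as different, and writing
$P\subset Q$ for cubes includes the requirement $\ell(P)\le\ell(Q)$. Let
$\cD(Q)$ be the family of all cubes $P\subset Q$, and let
$B_Q=B(x_Q,\ell(Q))$. Since $a\le\frac12$,
\begin{equation}\label{eq-nested}
tB_P\subset tB_Q\quad\text{if }P\subset Q\text{ and }t\ge2.
\end{equation}
The set $X_0$ of points which lie in a cube of every generation has full
measure. For a family $\cF$ of cubes, put
$m(\cF)=\sum_{Q\in\cF}\mu(Q)$, and let $\pi_\cF(P)$ be the smallest cube
in $\cF$ containing $P$, if there is one.

A \emph{tree} with \emph{top} $R$ is a family $\cT\subset\cD(R)$ such that
$R\in\cT$, and $Q\in\cT$ whenever $P\subset Q\subset R$ and $P\in\cT$. Its
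\emph{exits} are the cubes outside $\cT$ whose parents belong to $\cT$.
They are pairwise disjoint. A tree is \emph{trivial} if it consists of
one cube. The \emph{cost} of a collection of trees is the sum of the
measures of their tops.

\begin{lem}\label{lem-tree}
Let $\cT$ be a tree with top $R$, and let $\{\cT_i\}$ be a countable
collection of trees with cost $A$. Then $\cT$ has a partition into trees,
with cost at most $\mu(R)+2A$, each of which is either contained in some
$\cT_i$ or disjoint from all $\cT_i$.
\end{lem}

\begin{proof}
Let $\cF$ consist of $R$ and those tops and exits of the trees $\cT_i$
which belong to $\cT$. Then $m(\cF)\le\mu(R)+2A$. Partition $\cT$ into the
trees $\{P\in\cT:\pi_\cF(P)=S\}$, $S\in\cF$. A cube in $\cT\setminus\cF$
belongs to $\cT_i$ if and only if its parent does. Hence $P\in\cT$ belongs
to $\cT_i$ if and only if $\pi_\cF(P)$ does.
\end{proof}

We say that $P$ is \emph{$\tau$-deep} in $R$ if $\ell(P)<\ell(R)$ and
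$\tau^{-1}B_P\subset R$. Given a family $\cF$, let $\cF^\tau$ be the set
of cubes $P$ for which the following statement \emph{fails}:
\begin{equation}\label{eq-deep}
P\text{ is $\tau$-deep in every }R\in\cF\text{ with }
\ell(R)\ge\tau\ell(P)\text{ and }R\cap\tau^{-1}B_P\ne\emptyset.
\end{equation}
Note that $\cF\subset\cF^\tau$. The next estimate is of a standard type,
cf.~\cite{DS}.

\begin{lem}\label{lem-deep}
$m(\cF^\tau)\le\tau^{-C}m(\cF)$.
\end{lem}

\begin{proof}
It is enough to treat $\cF=\{R\}$. Every $P\in\cF^\tau$ has
$\ell(P)\le\ell(R)/\tau$. Those with $\ell(P)>\frac12\tau\ell(R)$ belong
to at most $C\log(1/\tau)$ generations and lie in $3\tau^{-2}B_R$, so they
contribute at most $\tau^{-C}\mu(R)$. For the remaining ones,
$\tau^{-1}B_P$ meets both $R$ and $X\setminus R$. Thus $P$ lies in the set
in (d) for $R$, with $t=2\ell(P)/(\tau\ell(R))\le1$. Summing over the
generations, these cubes contribute at most $C\mu(R)$.
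\end{proof}

\section{Quantitative differentiation}

In this section, $f:X\to Y$ is $1$-Lipschitz and $\mu$ is any
$p$-admissible measure.

\begin{deff}\label{deff-flat}
Let $V$ be a finite-dimensional subspace of $Y$ and $L\ge1$. The map $f$
is \emph{$(\eps,L)$-flat along $V$} at a cube $Q$ if for every $x\in2B_Q$,
\begin{enumerate}
\item[(i)] $\dist(f(x)-f(x_Q),V)\le\eps\ell(Q)$;
\item[(ii)] for each $v\in V$ with $\|v\|\le\ell(Q)$ there is $y\in X$ such that
\[
d(x,y)\le L\|v\|+\eps\ell(Q)\quad\text{and}\quad
\|f(y)-f(x)-v\|\le\eps\ell(Q)/L.
\]
\end{enumerate}
\end{deff}

\begin{thm}\label{thm-corona}
For every $0<\eps\le\frac12$ there is $1\le L\le\eps^{-C}$, depending only
on $\eps$ and the data, such that the following holds. For each cube
$Q_0$, the family $\cD(Q_0)$ has a partition into trees with cost at most
$\eps^{-C}\mu(Q_0)$, and for each nontrivial tree $\cT$ in it there is a
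subspace $V$ with $\dim V\le\sigma$ such that $f$ is $(\eps,L)$-flat along
$V$ at every $Q\in\cT$.
\end{thm}

We first construct the vector fields. This is the counterpart of the test
argument in~\cite{BBS}.

\begin{lem}\label{lem-field}
There is $\ka=\eps^C$ with the following property. Let $Q$ be a cube and
let $\xi\in Y^*$ satisfy
\begin{equation}\label{eq-xi}
\|\xi\|=1\quad\text{and}\quad
\xi(f(z)-f(x_Q))>\eps\ell(Q)\quad\text{for some }z\in2B_Q.
\end{equation}
Then there are a vector field $W$ with $|W|\in L^1(X)$, and a Borel set
$E\subset X_0\cap4\la B_Q$ with $\mu(E)\ge\ka\mu(Q)$, such that
\begin{equation}\label{eq-div}
\biggl|\int_XD_Wu\,d\mu\biggr|\le\frac1{\ell(Q)}\int_X|u|\,d\mu
\quad\text{for all Lipschitz }u:X\to\R,
\end{equation}
and such that $F=D_Wf$ and $g=|W|$ satisfy
\begin{equation}\label{eq-persist}
\xi(F_S)\ge\ka\quad\text{and}\quad g_S\le1
\end{equation}
for every cube $S$ which meets $E$ and has $\ell(S)\le\ell(Q)$.
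\end{lem}

\begin{proof}
The balls $B_1=B(z,\frac14\eps\ell(Q))$ and
$B_2=B(x_Q,\frac14\eps\ell(Q))$ lie in $3B_Q$ and have measure at least
$\eps^C\mu(3B_Q)$. For Lipschitz $u$, let
\[
\Phi(u)=\frac{\mu(Q)}{\ell(Q)}(u_{B_1}-u_{B_2}).
\]
The Poincar\'e inequality on $3B_Q$ gives
\[
|\Phi(u)|\le\eps^{-C}\mu(Q)^{1/p'}
\biggl(\int_{3\la B_Q}|du(x)|_x^p\,d\mu(x)\biggr)^{1/p}.
\]
By the Hahn--Banach theorem there is a vector field $W$, vanishing outside
$3\la B_Q$, such that, with $g=|W|$,
\[
\int_XD_Wu\,d\mu=\Phi(u)\quad\text{and}\quad
\int_Xg^{p'}\,d\mu\le\eps^{-C}\mu(Q).
\]
We shall normalize $W$ at the end. Choosing $u=\xi\circ f$ shows that
$F=D_Wf$ satisfies $\int_X\xi(F)\,d\mu\ge\frac12\eps\mu(Q)$.

Let $U\subset4\la B_Q$ be the union of the cubes of size $\ell(Q)$ which
meet $3\la B_Q$. Fix $c_0>0$ and $K=\eps^{-C}$, with $c_0$ and $C$
depending only on the data, such that
\[
c_0\mu(U)\le\tfrac18\mu(Q),\quad
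K^{1-p'}\int_Xg^{p'}\,d\mu\le\tfrac18\eps\mu(Q)
\quad\text{and}\quad
K\ge\frac{\mu(Q)}{\mu(B_1)}+\frac{\mu(Q)}{\mu(B_2)}.
\]
Consider the maximal cubes $S\subset U$ with $\ell(S)\le\ell(Q)$ for which
$\xi(F_S)<c_0\eps$ or $g_S>K$, and let $E$ be the part of $U\cap X_0$ not
covered by them. The cubes of the first kind contribute at most
$\frac18\eps\mu(Q)$ to $\int_X\xi(F)\,d\mu$. So do the others, since for
them
\[
\int_S\xi(F)\,d\mu\le g_S\mu(S)\le K^{1-p'}(g_S)^{p'}\mu(S)
\le K^{1-p'}\int_Sg^{p'}\,d\mu.
\]
Therefore $\int_Eg\,d\mu\ge\int_E\xi(F)\,d\mu\ge\frac14\eps\mu(Q)$, and
H\"older's inequality yields $\mu(E)\ge\eps^C\mu(Q)$. Every cube $S$ which
meets $E$ and has $\ell(S)\le\ell(Q)$ satisfies $\xi(F_S)\ge c_0\eps$ and
$g_S\le K$. Replacing $W$ by $W/K$ gives both \eqref{eq-div}
and~\eqref{eq-persist}.
\end{proof}

Next, we turn information about averages into geometry. A vector $v\in Y$
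with $\|v\|\le1$ is a \emph{$\de$-direction} at a cube $P$ if for all
$x\in\de^{-1}B_P$ and $|t|\le1/\de$ there is $y\in X$ such that
\[
d(x,y)\le(|t|+\de)\ell(P)\quad\text{and}\quad
\|f(y)-f(x)-t\ell(P)v\|\le\de\ell(P).
\]

\begin{lem}\label{lem-transport}
There is $\tau=\de^C\le1/(4\la)$ with the following property. Let $P$ be a
cube, $\|v\|\le1$, and let $W$ be a vector field with $g=|W|\in L^1(X)$
and $F=D_Wf$. Assume that
\begin{equation}\label{eq-div-small}
\biggl|\int_XD_Wu\,d\mu\biggr|\le\frac\tau{\ell(P)}\int_X|u|\,d\mu
\quad\text{for all Lipschitz }u:X\to\R,
\end{equation}
and that $\|F_S-v\|\le\tau$ and $g_S\le1$ for all cubes $S$ which meet
$\tau^{-1}B_P$ and satisfy $\tau\ell(P)\le\ell(S)\le\ell(P)$. Then $v$ is
a $\de$-direction at $P$.
\end{lem}

\begin{proof}
Write $\ell=\ell(P)$, fix $x\in\de^{-1}B_P$ and assume that
$\tau\le\frac13\de$. The hypotheses also hold for $-W$ and $-v$, so it is
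enough to consider $0\le t\le1/\de$. Fix a smooth nonincreasing
$\eta:\R\to[0,1]$ with $\eta=1$ on $(-\infty,\frac12]$ and $\eta=0$ on
$[1,\infty)$. With $\psi$ as in~\eqref{eq-psi}, let
\[
u_t(y)=\psi\biggl(\frac{f(y)-f(x)-t\ell v}{\de\ell}\biggr)\,
\eta\biggl(\frac{d(x,y)-t\ell}{\de\ell}\biggr).
\]
Any point $y$ with $u_t(y)>0$ is as required, and we shall show that
$\int_Xu_t\,d\mu>0$.

Let $A_t=\de^{-1}\eta\psi':X\to Y^*$ and $b_t=-\de^{-1}\psi\eta'\ge0$,
where all the functions have the same arguments as in $u_t$. Then
\[
\partial_tu_t=-A_t(v)+b_t\quad\text{and}\quad
\ell D_Wu_t=A_t(F)-b_tD_W(d(x,\cdot\,))\quad\text{a.e.}
\]
Since $d(x,\cdot\,)$ is $1$-Lipschitz, it follows that
\begin{equation}\label{eq-transport}
\partial_tu_t+\ell D_Wu_t\ge A_t(F-v)+b_t(1-g)\quad\text{a.e.}
\end{equation}
The functions $u_t$, $A_t$ and $b_t$ vanish outside $3\de^{-1}B_P$.
Consider the cubes $S$ which meet this ball and belong to the generation
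with $\tau\ell\le\ell(S)<\tau\ell/a$. They lie in $B^*:=4\de^{-1}B_P$.
By~\eqref{eq-psi}, $A_t$ and $b_t$ are bounded by $C/\de$ and oscillate by
at most $C\de^{-2}\tau^\alpha$ on each $S$. Thus the integral over $S$ of
the right-hand side in~\eqref{eq-transport} is at least
\[
\mu(S)\bigl(A_t(x_S)(F_S-v)+b_t(x_S)(1-g_S)\bigr)
-C\de^{-2}\tau^\alpha\int_S(1+g)\,d\mu
\ge-C\de^{-2}\tau^\alpha\mu(S).
\]
Summing over $S$ and using~\eqref{eq-div-small} gives
\[
\frac d{dt}\int_Xu_t\,d\mu\ge-C\de^{-2}\tau^\alpha\mu(B^*).
\]
As $u_0=1$ on $B(x,c\de\ell)$, we conclude from~\eqref{eq-sigma} that
\[
\int_Xu_t\,d\mu\ge(c\de^{2\sigma}-C\de^{-3}\tau^\alpha)\mu(B^*)
\quad\text{for }0\le t\le1/\de.
\]
This is positive when $\tau$ is a sufficiently high power of $\de$.
\end{proof}

The martingale inequality now shows that Lemma~\ref{lem-transport} applies
to most cubes near $E$. It is essential that $\ka$ does not depend on
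$\de$.

\begin{prop}\label{prop-direction}
Let $Q$, $\xi$, $\ka$ and $E$ be as in Lemma~\ref{lem-field}, and let
$0<\de\le\frac12$. Then the family of cubes
\[
\cC=\{P:\ell(P)\le\ell(Q)\text{ and }4\la B_P\cap E\ne\emptyset\}
\]
has a partition into trees with cost at most $\de^{-C}\mu(Q)$, such that
for each nontrivial tree there is a vector $v$ with $\xi(v)\ge\ka$ which
is a $\de$-direction at all of its cubes.
\end{prop}

\begin{proof}
Take $W$, $F$ and $g$ from Lemma~\ref{lem-field} and $\tau$ from
Lemma~\ref{lem-transport}. Let $\cG$ be the family of cubes which meet $E$
and have size at most $\ell(Q)$. It is a union of trees whose tops have
size $\ell(Q)$. Let $\cF_0$ be the set of these tops and $\cE$ the set of
exits of these trees. Then $m(\cE)\le m(\cF_0)\le C\mu(Q)$. Inductively,
let $\cF_{i+1}$ consist, for all $R\in\cF_i$, of the maximal cubes
$S\in\cG$ such that $S\subset R$ and $\|F_S-F_R\|>\tau$.

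On $U_0=\bigcup_{R\in\cF_0}R$, define $\widetilde F=F_S$ on each $S\in\cE$
and $\widetilde F=F$ elsewhere. By \eqref{eq-persist} for the parent and
the doubling property, $g_S\le C$ for $S\in\cE$. By \eqref{eq-persist} and
Lebesgue's differentiation theorem, $g\le1$ a.e.\ on the rest of $U_0$.
Hence $\|\widetilde F\|\le C$ a.e. Also, $\widetilde F_S=F_S$ for
$S\in\cG$. Let $\Sigma_i$ be the $\sigma$-algebra of those Borel subsets
of $U_0$ which either contain or miss each cube in $\cF_i$. These
$\sigma$-algebras increase with $i$, and the conditional expectations
$M_i$ of $\widetilde F$ with respect to them satisfy
$\|M_i-M_{i-1}\|>\tau$ on the cubes in $\cF_i$. Thus \eqref{eq-cotype}
shows that
\[
m(\cF)\le C\tau^{-q}\mu(Q),\quad\text{where }
\cF=\cE\cup\bigcup_{i\ge0}\cF_i.
\]

Let $\cB=\cF^\tau\cup\{P\in\cC:\ell(P)>\tau\ell(Q)\}$.
By~\eqref{eq-nested}, $\cC$ is a disjoint union of trees with tops of size
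$\ell(Q)$ and cost at most $C\mu(Q)$. Together with Lemma~\ref{lem-deep}
this gives $m(\cB)\le\de^{-C}\mu(Q)$. Apply Lemma~\ref{lem-tree} to each
of these trees and the trivial trees $\{P\}$, $P\in\cB$. We obtain a
partition of $\cC$, with cost at most $\de^{-C}\mu(Q)$, whose nontrivial
trees are disjoint from $\cB$.

Let $P\in\cC\setminus\cB$. The ball $\tau^{-1}B_P$ meets $E$ and hence a
cube in $\cF_0$. By~\eqref{eq-deep}, $R=\pi_\cF(P)$ therefore exists and
$P$ is $\tau$-deep in $R$. Let $S$ be a cube which meets $\tau^{-1}B_P$
and satisfies $\tau\ell(P)\le\ell(S)\le\ell(P)$. Then $S\subset R$, and so
$\pi_\cF(S)\subset R$. On the other hand, $P$ is $\tau$-deep in
$\pi_\cF(S)$ by~\eqref{eq-deep}. It follows that $\pi_\cF(S)=R$.

One such cube $S$ meets $E$, so $R\in\cG$, and thus $R\in\cF_i$ for some
$i$. For every such $S$, the equality $\pi_\cF(S)=R$ now implies that
$S\in\cG$ and $\|F_S-F_R\|\le\tau$. By~\eqref{eq-persist} we have
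$g_S\le1$, $\|F_R\|\le1$ and $\xi(F_R)\ge\ka$. Finally,
\eqref{eq-div-small} follows from \eqref{eq-div} since
$\ell(P)\le\tau\ell(Q)$. Lemma~\ref{lem-transport} shows that $v=F_R$ is a
$\de$-direction at $P$. Since $\cF\subset\cB$, the cube $R$ is the same
for all $P$ in a nontrivial tree of the partition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-corona}]
Take $\ka$ from Lemma~\ref{lem-field}, and let
$k_*=\lfloor\sigma\rfloor+1$ and $L=(2/\ka)^{k_*}$. Let $\de=\eps^C$ be so
small that
\[
\de\le\ka,\quad\de\le\frac1{L+3}\quad\text{and}\quad k_*\de\le\frac\eps L.
\]
One more requirement on $\de$ appears below. By a \emph{$k$-frame} at a
cube $Q$, $0\le k\le k_*$, we mean a sequence $v_1,\dots,v_k$ of
$\de$-directions at $Q$ such that
\[
\dist(v_i,\spn\{v_1,\dots,v_{i-1}\})\ge\ka,\quad i=1,\dots,k.
\]
If $v=\sum_{i=1}^kt_iv_i$, then $|t_k|\le\|v\|/\ka$ and
$\|v-t_kv_k\|\le(1+1/\ka)\|v\|$. Iterating this gives
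\begin{equation}\label{eq-coeff}
\sum_{i=1}^k|t_i|\le\bigl((1+1/\ka)^k-1\bigr)\|v\|\le L\|v\|.
\end{equation}
Let $x\in2B_Q$ and $\sum_i|t_i|\le L$. We can move from $x$ in the
directions $v_1,\dots,v_k$, one after the other, without leaving
$\de^{-1}B_Q$. This produces $y\in X$ with
\begin{equation}\label{eq-move}
\frac{d(x,y)}{\ell(Q)}\le\sum_{i=1}^k|t_i|+k\de\quad\text{and}\quad
\biggl\|\frac{f(y)-f(x)}{\ell(Q)}-\sum_{i=1}^kt_iv_i\biggr\|\le k\de.
\end{equation}
By \eqref{eq-coeff} and~\eqref{eq-move}, the span of a frame at $Q$
satisfies (ii) in Definition~\ref{deff-flat}.

Suppose that $k=k_*$, and apply \eqref{eq-move} with $x=x_Q$ to all
$t\in[0,1/k]^k\cap3kL\de\Z^k$. By~\eqref{eq-coeff}, the vectors
$\sum_it_iv_i$ are $3k\de$-separated. As $f$ is $1$-Lipschitz, the
resulting points $y\in2B_Q$ are $k\de\ell(Q)$-separated, and hence
$(3k^2L\de)^{-k}\le C\de^{-\sigma}$. Since $k_*>\sigma$, this is false
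when $\de$ is a sufficiently high power of $\eps$. We fix such a $\de$, so
that no cube has a $k_*$-frame.

Call a tree \emph{good} if it is trivial, or if $f$ is $(\eps,L)$-flat at
all of its cubes along one subspace of dimension at most $\sigma$. We
prove the following claim by downward induction on $k$, with a constant
$C_1$ depending only on the data.

\medskip\noindent
\emph{Claim. If the cubes of a tree $\cT$ with top $R$ have a common
$k$-frame, then $\cT$ has a partition into good trees with cost at most
$\de^{-C_1(k_*-k)}\mu(R)$.}
\medskip

For $k=k_*$ there is nothing to prove. Let $k<k_*$, let $V$ be the span of
the frame, and let $\cN$ be the set of $Q\in\cT$ at which (i) in
Definition~\ref{deff-flat} fails for some $x\in2B_Q$. For each $Q\in\cN$,
the Hahn--Banach theorem gives a functional $\xi_Q$ which vanishes on $V$
and satisfies~\eqref{eq-xi}. Let $E_Q$ and $\cC_Q$ be the corresponding
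set and family in Proposition~\ref{prop-direction}. Note that
$Q\in\cC_Q$.

Go through $\cN$ in order of nonincreasing size, and select $Q$ unless it
belongs to $\cC_{Q'}$ for a previously selected $Q'$. The families $\cC_Q$
of the selected cubes cover $\cN$. If $Q$ is selected after $Q'$, then
$4\la B_Q$, which contains $E_Q$, does not meet $E_{Q'}$. The sets $E_Q$
of the selected cubes are thus pairwise disjoint subsets of $4\la B_R$,
and
\[
\sum_{Q\text{ selected}}\mu(Q)\le\frac1\ka\sum_{Q\text{ selected}}\mu(E_Q)
\le\frac C\ka\mu(R).
\]
Now apply Lemma~\ref{lem-tree} to $\cT$ and all the trees which
Proposition~\ref{prop-direction} provides for the selected cubes. This
partitions $\cT$ into trees $\cT'$ with cost at most $\de^{-C_1}\mu(R)$.
If $\cT'$ is trivial or disjoint from $\cN$, then it is good. Otherwise,
its cubes have a common $\de$-direction $v$ with
$\dist(v,V)\ge\xi_Q(v)\ge\ka$ for some $Q$. They then have a common
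$(k+1)$-frame, and we partition $\cT'$ further using the induction
hypothesis. This proves the claim.

The theorem is the case $k=0$ and $\cT=\cD(Q_0)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm-UR} and~\ref{thm-pieces}}

In this section $X$ is Ahlfors $s$-regular, $\sigma=s$, and $Q_0$ is a
cube with $\ell(Q_0)\le\diam X$. Then $\mu(P)$ is comparable to
$\ell(P)^s$ for $P\subset Q_0$, and $\mu(A)$ is comparable to $\Hs(A)$ for
Borel sets $A\subset X$.

We first show that a map into $\R^s$ which is approximately open on a
tree can rarely fold. The principle that folding consumes measure goes
back to G.~David~\cite{David88}. Let $\ga=a^6$, so that $\ga\le a/20$.

\begin{lem}\label{lem-fold}
Let $s$ be an integer, $L\ge1$, $\cT\subset\cD(Q_0)$ a tree with top $R$,
and $h:X\to\R^s$ an $s^2$-Lipschitz map. Assume that whenever $P\in\cT$,
$x\in2B_P$ and $|h(x)-z|\le\ell(P)/L$, there is $y\in X$ with
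\begin{equation}\label{eq-open}
d(x,y)\le2\ell(P)\quad\text{and}\quad|h(y)-z|\le a\ell(P)/L.
\end{equation}
Call $P\in\cT$ \emph{folded} if there are $x,x'\in2B_P$ with
\[
d(x,x')\ge a\ell(P)\quad\text{and}\quad|h(x)-h(x')|\le\frac{\ga\ell(P)}{2L}.
\]
Then the sum of $\mu(P)$ over all folded cubes is at most $CL^s\mu(R)$.
\end{lem}

\begin{proof}
By truncating $\cT$ we may assume that it is finite. The function
\[
\rho(x)=\min_{P\in\cT}\bigl(d(x,x_P)+\ell(P)\bigr)
\]
is $1$-Lipschitz, bounded away from zero, and at most $4\ell(P)$ on $3B_P$
for $P\in\cT$. The $5$-covering lemma gives a finite set $Z\subset3B_R$
such that the balls $B(w,\ga\rho(w)/50)$, $w\in Z$, are disjoint, while
the balls $B(w,\ga\rho(w)/10)$ cover $3B_R$. For $z\in\R^s$, let
$Z(z)=\{w\in Z:|h(w)-z|\le3s^2\rho(w)\}$. Then
\begin{equation}\label{eq-mult}
\int_{\R^s}\#Z(z)\,dz\le C\sum_{w\in Z}\rho(w)^s\le C\mu(R).
\end{equation}

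Let $P$ be folded, with $x$ and $x'$ as above, and let
$|z-h(x)|\le\ga\ell(P)/(2L)$. We claim that
\begin{equation}\label{eq-two}
Z(z)\cap3B_P\text{ contains two points at distance at least }
\tfrac12a\ell(P).
\end{equation}
Put $t_i=a^i\ga\ell(P)$ and $y_0=x$. Suppose that $y_i$ has been found,
with $|h(y_i)-z|\le t_i/L$. If $\rho(y_i)>t_i$, we stop. Otherwise, the
cube realizing $\rho(y_i)$ is contained in a cube $P_i\in\cT$ of size
$t_i$, and $y_i\in2B_{P_i}$. Then \eqref{eq-open} gives $y_{i+1}$ with
$d(y_i,y_{i+1})\le2t_i$ and $|h(y_{i+1})-z|\le t_{i+1}/L$. After finitely
many steps we stop at a point $y$ with
\[
d(x,y)\le4\ga\ell(P)\quad\text{and}\quad|h(y)-z|\le\rho(y).
\]
As $y\in3B_P\subset3B_R$, there is $w\in Z$ with $d(y,w)<\ga\rho(w)/10$.
Then $\frac12\rho(y)\le\rho(w)\le2\rho(y)\le8\ell(P)$. Hence $w\in Z(z)$
and $d(x,w)\le5\ga\ell(P)\le\frac14a\ell(P)$. The same construction can
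be started at $x'$, and \eqref{eq-two} follows.

Next, for fixed $z$, at most $C\#Z(z)$ cubes satisfy~\eqref{eq-two}.
Indeed, choose maximal $\ell_j$-separated sets $Z_j\subset Z(z)$,
$j\in\Z$, with $Z_j\subset Z_{j+1}$. If $P\in\cD_j$
satisfies~\eqref{eq-two}, then $4B_P$ contains two distinct points of
$Z_{j+4}$. Their distance is less than $\ell_{j-4}$, so one of them lies
in $Z_{j+4}\setminus Z_{j-4}$. A given point lies in this difference for
at most eight values of $j$, and for each $j$ it lies in at most $C$ of
the balls $4B_P$, $P\in\cD_j$. This proves the bound. Integrating it with
respect to $z$ yields
\[
\sum_{P\text{ folded}}\biggl(\frac{\ga\ell(P)}{2L}\biggr)^s
\le C\int_{\R^s}\#Z(z)\,dz,
\]
and \eqref{eq-mult} completes the proof.
\end{proof}

For distinct $x,y\in Q_0\cap X_0$, let $P(x,y)$ be the cube
$P\subset Q_0$ with $x\in P$ and $a\ell(P)\le d(x,y)<\ell(P)$. Note that
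$x,y\in2B_P$. The following lemma is the coding argument of
Jones~\cite{Jones}, and we include its short proof.

\begin{lem}\label{lem-code}
Let $\theta>0$ and $\cB\subset\cD(Q_0)$, with $m(\cB)\le A\mu(Q_0)$. Then
there are Borel sets $E_1,\dots,E_J\subset Q_0\cap X_0$, where $J$ depends
only on $A$, $\theta$ and the data, such that
$\mu(Q_0\setminus\bigcup_iE_i)\le\theta\mu(Q_0)$ and $P(x,y)\notin\cB$
whenever $x\ne y$ belong to the same $E_i$.
\end{lem}

\begin{proof}
For each $P\in\cB$, list all pairs $\{S,S'\}$ of distinct cubes in
$\cD(Q_0)$ which have size $a\ell(P)$ and meet $2B_P$. If
$P(x,y)\in\cB$, then $x\in S$ and $y\in S'$ for a listed pair. The number
$\nu(x)$ of listed pairs with $x\in S\cup S'$ satisfies
$\int_X\nu\,d\mu\le CA\mu(Q_0)$.

Give each point the empty word in the letters $0$ and $1$, and treat the
pairs in order of nonincreasing size. When $\{S,S'\}$ is treated, the word
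is constant on $S$ and on $S'$. If the two words are equal, append $0$ to
one of them and $1$ to the other. If one is a proper prefix of the other,
append to the shorter word the letter which differs from the next letter
of the longer one. Otherwise do nothing. From then on, the words of any
$x\in S$ and $y\in S'$ differ. The final word of $x$ has length at most
$\nu(x)$. It remains to sort the points of $Q_0\cap X_0$ with
$\nu(x)\le CA/\theta$ according to their final words.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-pieces}]
Up to a null set, $B$ is covered by at most $C$ cubes $Q_0$ with
$ar<\ell(Q_0)\le r$. It is therefore enough to decompose one such cube,
with $C\theta\mu(Q_0)$ on the right-hand side in~(a).

Let $k$ be the largest integer less than $s$, and choose $\eps$ so that
$\eps^{s-k}\le\theta$ and $s^2\eps\le a$. Apply Theorem~\ref{thm-corona},
and let $\cF$ be the set of tops. A cube $P\subset Q_0$ then belongs to
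the tree with top $\pi_\cF(P)$. Call a nontrivial tree \emph{full} if its
subspace $V$ has dimension $s$, and call the cubes in the other nontrivial
trees \emph{collapsed}. If $Q$ is collapsed, then $\dim V\le k$, and (i)
in Definition~\ref{deff-flat} shows that
\begin{equation}\label{eq-collapse}
f(Q)\text{ is covered by at most }C\eps^{-k}\text{ balls of radius }
2\eps\ell(Q).
\end{equation}
Summing over the maximal collapsed cubes, we see that the union $\Omega$
of all collapsed cubes satisfies $\Hs(f(\Omega))\le C\theta\mu(Q_0)$.
Almost every point lies in only finitely many tops. If $s$ is not an
integer, then there are no full trees, so $\mu(Q_0\setminus\Omega)=0$ and
we are done.

Let $s$ be an integer, and consider a full tree with top $R$ and subspace
$V$. An Auerbach basis of $V$ gives a projection $\Pi:Y\to V$ with
$\|\Pi\|\le s$ and a linear isomorphism $T:V\to\R^s$ with
$\|v\|\le|Tv|\le s\|v\|$. Put
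\[
h_R(x)=T\Pi(f(x)-f(x_R)).
\]
This map is $s^2$-Lipschitz, and (ii) in Definition~\ref{deff-flat}, with
$v=T^{-1}(z-h_R(x))$, shows that it satisfies~\eqref{eq-open}. For the
other $R\in\cF$, put $h_R=0$.

Choose $N$, depending only on $\theta$ and the data, so that the set
$\Omega'$ of points lying in more than $N$ cubes from $\cF$ has measure at
most $\theta\mu(Q_0)$. Let
\[
b=\frac\ga{2L},\quad K=1+\frac{4s^2}b\quad\text{and}\quad
\tau=\frac{ab}{8s^2NK^N}.
\]
Let $\cB$ consist of $\cF^\tau\cap\cD(Q_0)$ and the folded cubes of all
full trees. By Lemmas~\ref{lem-deep} and~\ref{lem-fold},
$m(\cB)\le(\tau^{-C}+CL^s)\eps^{-C}\mu(Q_0)$. Take the sets $E_i$ from
Lemma~\ref{lem-code} and remove $\Omega\cup\Omega'$ from them. Then (a)
holds, and the number of sets depends only on $\theta$ and the data.

Let $x\ne y$ belong to $E_i$, and put $P=P(x,y)$ and $R=\pi_\cF(P)$. The
cube $P$ is neither a top nor collapsed, so its tree is full. Since $P$ is
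not folded,
\begin{equation}\label{eq-lower}
b\,d(x,y)\le|h_R(x)-h_R(y)|\le s^2\|f(x)-f(y)\|,
\end{equation}
which proves~(b).

For (c), let $n(S)$ be the number of cubes in $\cF$ containing the cube
$S$, and define $G:E_i\to\R^s$ by
\[
G(x)=\sum_{S\in\cF,\ x\in S}K^{n(S)}h_S(x).
\]
Let $x$, $y$, $P$ and $R$ be as above. By~\eqref{eq-deep}, the cubes
$S\in\cF$ with $S\supset R$ contain both $x$ and $y$, while every other
$S\in\cF$ which contains $x$ or $y$ has $\ell(S)<\tau\ell(P)$. As
$|h_S|\le s^2\ell(S)$ on $S$, the latter cubes contribute at most
\[
2NK^Ns^2\tau\ell(P)\le\tfrac14b\,d(x,y)
\]
to $|G(x)-G(y)|$. The cubes $S\supset R$, $S\ne R$, contribute at most
\[
\sum_{j=1}^{n(R)-1}K^js^2d(x,y)\le\tfrac14K^{n(R)}b\,d(x,y).
\]
Using \eqref{eq-lower} for the remaining term $S=R$, we obtain
\[
\tfrac12b\,d(x,y)\le|G(x)-G(y)|\le K^N(s^2+b)\,d(x,y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-UR}]
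Apply Theorem~\ref{thm-pieces} to the inclusion $X\to Y$. For sufficiently
small $\theta$, depending only on the data, (a) gives
$\mu(B\setminus\bigcup_iE_i)\le\frac12\mu(B)$. Thus
$\mu(E_i)\ge\mu(B)/(2M)$ for some $i$, and (c) concludes the proof.
\end{proof}

\section{Consequences of Theorems~\ref{thm-pieces} and~\ref{thm-corona}}
\label{sect-cons}

The embedding in Theorem~\ref{thm-UR} can be weakened to a condition which
is also necessary.

\begin{cor}
A complete Ahlfors $s$-regular space $X$ supporting a $p$-Poincar\'e
inequality, $p<\infty$, is uniformly rectifiable if and only if there is
$\theta>0$ such that for every ball $B$ of radius $r\le\diam X$, some
$1$-Lipschitz map $f:X\to\ell^2$ satisfies $\Hs(f(B))\ge2\theta r^s$.
\end{cor}

\begin{proof}
Given such a map, one of the sets in Theorem~\ref{thm-pieces} satisfies
$C\mu(E_i)\ge\Hs(f(E_i))\ge\theta r^s/M$, and (c) applies to it.
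Conversely, a bi-Lipschitz map from a big piece of $B$ into
$\R^s\subset\ell^2$ can be extended coordinatewise to a Lipschitz map on
$X$, and then rescaled.
\end{proof}

Hyde--Villa--Violo~\cite{HVV} ask whether a version of Dorronsoro's
theorem on affine approximation holds in spaces with a Poincar\'e
inequality. Theorem~\ref{thm-corona} gives the following weak form of it
for subsets of $Y$. No Ahlfors regularity is assumed, but we do not obtain
a square function estimate.

\begin{cor}
Let $\mu$ be a $p$-admissible measure on a closed set $X\subset Y$, let
$u:X\to\R$ be $1$-Lipschitz and $0<\eps\le\frac12$. Given a cube $Q_0$,
let $\cB$ be the family of cubes $Q\subset Q_0$ for which there is no
$\xi\in Y^*$ with $\|\xi\|\le2$ and
\[
\sup_{x\in2B_Q}|u(x)-u(x_Q)-\xi(x-x_Q)|\le\eps\ell(Q).
\]
Then $m(\cB)\le\eps^{-C}\mu(Q_0)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm-corona}, with $\frac13\eps$ in place of $\eps$, to
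$f(x)=(x,u(x))$, where $Y\times\R$ has the maximum norm. Suppose that $f$
is flat along $V$ at $Q$, and let $(w,t)\in V$ have norm $\ell(Q)$. As $u$
is $1$-Lipschitz, (ii) in Definition~\ref{deff-flat} gives
$|t|\le\|w\|+\frac13\ell(Q)$. Hence $\|w\|\ge\frac23\ell(Q)$ and
$|t|\le2\|w\|$. By the Hahn--Banach theorem, $V$ lies in the graph of some
$\xi\in Y^*$ with $\|\xi\|\le2$. Now (i) shows that $Q\notin\cB$. Thus
$\cB$ consists of tops only.
\end{proof}

Finally, the polynomial bound in Theorem~\ref{thm-corona} gives a rate in
the nonembeddability of spaces of noninteger dimension, such as those in
\cite{BoPa} and~\cite{Laakso}. For the Heisenberg group and other Carnot
groups, rates of this form are due to Austin--Naor--Tessera~\cite{ANT} and
Li~\cite{Li}.

\begin{cor}
Let $X$ be a complete Ahlfors $s$-regular space supporting a
$p$-Poincar\'e inequality, $p<\infty$, where $s$ is not an integer. Let
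$f:X\to Y$ be $1$-Lipschitz and let $B$ be a ball of radius
$r\le\diam X$. Then for every $0<t<c$ there are $x,y\in B$ such that
\[
d(x,y)\ge tr\quad\text{and}\quad
\|f(x)-f(y)\|\le\frac{C\,d(x,y)}{(\log(1/t))^c}.
\]
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm-corona} to a cube $Q_0\subset B$ with
$cr\le\ell(Q_0)\le r$, and let $k=\lfloor s\rfloor<s$. Each generation in
$\cD(Q_0)$ has total measure $\mu(Q_0)$, so one of the first
$\lfloor\eps^{-C}\rfloor+1$ generations contains a cube $Q$ which is not a
top. It satisfies~\eqref{eq-collapse}. The preimage in $Q$ of one of the
covering balls has measure at least $c\eps^k\ell(Q)^s$, and thus contains
points $x$ and $y$ with $d(x,y)\ge c\eps^{k/s}\ell(Q)$. For these points,
\[
\|f(x)-f(y)\|\le C\eps^{1-k/s}d(x,y)\quad\text{and}\quad
d(x,y)\ge r\exp(-\eps^{-C_2}),
\]
where $C_2$ depends only on the data. Now take
$\eps=(\log(1/t))^{-1/C_2}$.
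\end{proof}

\end{document}
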